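\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{corX}[thmX]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{constr}[equation]{Construction}
\newcommand{\nc}{\newcommand}
\nc{\sX}{\mathcal{X}} \nc{\sY}{\mathcal{Y}} \nc{\sF}{\mathcal{F}}
\nc{\sH}{\mathcal{H}} \nc{\sO}{\mathcal{O}}
\nc{\D}{\mathbf{D}} \nc{\Dc}{\mathbf{D}_{\mathrm{c}}}
\nc{\DB}{\mathbf{D}^{\triangleleft}}
\nc{\DBc}{\mathbf{D}^{\triangleleft}_{\mathrm{c}}}
\nc{\SH}{\mathbf{SH}} \nc{\DM}{\mathbf{DM}} \nc{\R}{\mathbf{R}}
\nc{\A}{\mathbf{A}} \nc{\C}{\mathbf{C}} \nc{\Q}{\mathbf{Q}}
\nc{\Gr}{\mathbf{Gr}} \nc{\Gm}{\mathbf{G}_m}
\nc{\Sm}{\mathrm{Sm}} \nc{\pt}{\mathrm{pt}} \nc{\ev}{\mathrm{ev}}
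\nc{\Perf}{\mathrm{Perf}^{\mathrm{gr}}}
\nc{\vb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Map}{Map} \DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym} \DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\QCoh}{QCoh}

\title{The stacky reconstruction theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to the concentration theorem. The genuine stable motivic
homotopy category of a quotient stack is glued from the Borel-type categories of
its fixed loci, and the concentration isomorphisms are the only gluing data. This
holds with arbitrary coefficients, for possibly singular quotients by reductive
groups over an algebraically closed field of characteristic zero, and by split
tori over any field. We deduce an algebraic model for rational torus-equivariant
motives, which is the motivic counterpart of a theorem of Greenlees and Shipley,
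and we construct torus-equivariant elliptic cohomology as a motivic ring spectrum.
\end{abstract}

\maketitle
\setlength{\parindent}{0em}
\parskip 0.6em

\section*{Introduction}

\subsection{Main results}

A quotient stack $\sX=[X/G]$ carries two kinds of cohomology theories.
\emph{Borel-type} theories, such as equivariant Chow groups, are determined by
their values on the schemes mapping to $\sX$. \emph{Genuine} theories, such as the
K-theory of equivariant vector bundles, are not. They are represented in
$\infty$-categories $\SH^\triangleleft(\sX)$ and $\SH(\sX)$, respectively
\cite{Hoyois,KR}. Intersection theory takes place in the first, and the functor
$\SH(\sX)\to\SH^\triangleleft(\sX)$ loses a great deal of information.

The concentration theorem of \cite{AKLPR}, categorified in \cite{KRconc}, compares
the Borel-type theory of a stack with that of a fixed locus, at the price of
inverting Euler classes. We show that all these comparisons, taken together,
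determine the whole genuine category, with nothing inverted.

We work in one of two settings:
\begin{itemize}
\item[(R)] $k$ is algebraically closed of characteristic zero, and $G$ is a
reductive group, not necessarily connected;
\item[(T)] $k$ is any field and $G$ is a split torus. Here every closed subgroup
scheme of $G$ counts as reductive.
\end{itemize}
Fix a commutative ring spectrum $\Lambda\in\SH(k)$, for example the sphere. Write
$\D(\sX)$ and $\DB(\sX)$ for the categories of $\Lambda$-modules in $\SH(\sX)$ and
$\SH^\triangleleft(\sX)$. A subscript ``c'' indicates the constructible objects;
we have $\D(\sX)=\Ind\Dc(\sX)$.

Call a representation \emph{standard} if it has the form
$V=\bigoplus(\rho\oplus\rho^\vee)$, where $\rho$ runs through a finite set of
irreducibles. These are ordered by inclusion of the sets. A reductive subgroup
$H$ is \emph{$V$-saturated} if it is the pointwise stabilizer of $V^H$. The
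conjugacy classes of such subgroups form a finite poset $P_V$. Let $J_V$ be the
poset of nonempty chains in $P_V$. For $\tau\in J_V$ we set
\[
 \sX_\tau=\coprod_{\sigma}\,[X^{H_s}/W_\sigma],\qquad
 W_\sigma=\Big(\bigcap_i N_G(H_i)\Big)\Big/H_0,\qquad
 E_\tau=V^{H_0}/V^{H_s}.
\]
Here $\sigma=(H_0\subsetneq\dots\subsetneq H_s)$ runs through the conjugacy
classes of flags of subgroups of type $\tau$. We regard $E_\tau$ as a vector
bundle on $\sX_\tau$, with Euler class $e(E_\tau)$.

\begin{thmX}[Stacky reconstruction]\label{thm:A}
Let $X$ be a $G$-quasi-projective scheme of finite type over $k$. There is a
symmetric monoidal equivalence
\[
 \Psi:\Dc([X/G])\xrightarrow{\ \sim\ }
 \varinjlim_V\ \varprojlim_{\tau\in J_V}\ \DBc(\sX_\tau)[e(E_\tau)^{-1}],
\]
where $V$ runs through the sufficiently large standard representations. It sends
the motive of a smooth $G$-scheme $Y$ over $X$ to the Borel-type motives of the
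fixed loci $Y^H$, together with the concentration isomorphisms between them.
\end{thmX}

The limits are finite and strict (as opposed to lax), and every functor in the
diagram is an inverse image. No orientation on $\Lambda$ is needed.

For a split torus $T$ and rational motivic cohomology, the right-hand side can be
computed. For $H\subseteq T$, let $S_H$ be the graded polynomial ring
$\Sym(X^*(T/H)_\Q)$, which is the rational Chow ring of $B(T/H)$. Let $S_\tau$ be
obtained from $S_{H_0}$ by inverting the weights of $E_\tau$. We define
\[
 \A(T)=\varinjlim_V\ \varprojlim_{\tau\in J_V}\ \Perf(S_\tau),
\]
where $\Perf$ denotes perfect complexes of graded modules. This category is purely
algebraic and does not depend on $k$. Let $\Gr$ be the derived $\infty$-category
of graded $\Q$-vector spaces. It acts on Voevodsky's category $\DM(k)_\Q$ through
the twists $\Q(n)[2n]$.

\begin{thmX}[Torus reconstruction]\label{thm:B}
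Let $T$ be a split torus over a field $k$, and let $\Lambda$ be the rational
motivic cohomology spectrum. There is a symmetric monoidal equivalence
\[ \D(BT)\simeq \Ind\A(T)\otimes_{\Gr}\DM(k)_\Q. \]
\end{thmX}

\subsection{Examples and applications}

\subsubsection{Stacks with the resolution property}
A stack of finite type with affine stabilizers and the resolution property is the
quotient of a quasi-affine scheme by $\mathrm{GL}_n$ \cite{Gross}. Over an
algebraically closed field of characteristic zero, Theorem~\ref{thm:A} therefore
applies to all such stacks, including those with non-reductive stabilizers.

\subsubsection{The multiplicative group}
Take $G=\Gm$, $X=\pt$, and $V$ with weights $\pm1$. The saturated subgroups are
$1$ and $\Gm$, so the limit over $J_V$ is the fibre product
\[ \Dc(k)\times_{\DBc(B\Gm)[e^{-1}]}\DBc(B\Gm). \]
An object is a motive of fixed points, a Borel-equivariant motive, and a
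concentration isomorphism between them. Larger $V$ bring in the subgroups $\mu_n$.

\subsubsection{K-theory}
Equivariant K-theory of smooth $G$-schemes is represented in $\SH(BG)$
\cite{HoyoisK}. Its Borel-type version is a completion of it.
Theorem~\ref{thm:A} shows that the uncompleted spectrum $\mathrm{K}^G(Y)$ is
nevertheless a functor of the Borel-type data $\Psi(Y)$, integrally. The same
holds for genuine cobordism and for every other genuine theory.

\subsubsection{Elliptic cohomology}
The theorems can also be used to build new genuine theories. Let $A$ be an
elliptic curve over a field of characteristic zero, with a nonzero invariant
differential, and set $A_T=\Hom(X^*(T),A)$. For a point $x\in A_T$, let
$T_x\subseteq T$ be the intersection of the kernels of the characters $\chi$ with
$\chi(x)=0$. Write $\DM^{\mathrm{per}}=\D(\Q)\otimes_\Gr\DM(k)_\Q$ for the
category of periodized motives.

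\begin{corX}\label{cor:C}
Over any field $k$ there is a symmetric monoidal, colimit-preserving functor
\[ \SH(BT)\to\QCoh(A_T)\otimes\DM^{\mathrm{per}} \]
whose value on a smooth $T$-scheme $Y$ has fibre $\kappa(x)\otimes M(Y^{T_x})$ at
each $x\in A_T$. Its right adjoint takes the unit to a commutative ring spectrum
in $\SH(BT)$.
\end{corX}

This is a motivic form of the theories of Grojnowski \cite{Groj} and
Ginzburg--Kapranov--Vasserot \cite{GKV}, with higher Chow groups in place of
singular cohomology.

\subsubsection{Limitations}
We do not reach the generality of \cite{AKLPR}, which allows arbitrary stacks
with affine stabilizers in any characteristic. We also prove algebraicity
(Theorem~\ref{thm:B}) only for tori.

\subsection{Proof}

Concentration and the universal property of $\SH$ produce the functor $\Psi$.
Mapping objects on both sides can be regarded as objects of $\D(BG)$. Using Luna's
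slice theorem, we show that such objects can be tested on smooth schemes $Z$ with
a single orbit type $G/H$, after inverting the Euler classes of bundles without
$H$-invariants. Over such a $Z$, every flag of subgroups with a fixed point can be
extended by the stabilizer of that point. A second use of concentration shows that
the extension does not change the contribution of the flag. The limit over $J_V$
then collapses to its term at $H$. That term lives on a scheme, where the genuine
and Borel-type theories agree.

\subsection{Related work}

Theorem~\ref{thm:B} is modelled on the theorem of Greenlees and Shipley \cite{GS}
for rational torus-equivariant spectra in topology. The idea of gluing the rings
$H^*(B(T/H))$ along flags of subgroups, with Euler classes inverted, comes from
their work and from earlier work of Greenlees. We do not use their results.

Ayala, Mazel-Gee and Rozenblyum \cite{AMR} describe topological $G$-spectra as a
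lax limit of Borel categories along Tate constructions. For finite groups, Krause
\cite{Krause} obtains strict pullback squares by restricting to compact objects,
an idea which we borrow. In motivic homotopy theory, Gepner and Heller \cite{GH}
developed geometric fixed points and isotropy separation for finite groups,
including the Tate square for a cyclic group of prime order; see also Bachmann
\cite{Bachmann}. Propositions~\ref{prop:geom} and~\ref{prop:cons} follow that
pattern. Proposition~\ref{prop:conc} is a version of the concentration theorems
of \cite{AKLPR,KR,KRconc}.

Equivariant elliptic spectra were constructed in topology in
\cite{Greenlees,GM}. Algebro-geometric theories of a different kind, based on
mapping stacks, appear in \cite{ST,BK}.

\subsection{Contents of the paper}

Section~\ref{sec:prelim} collects the geometry of fixed loci and flags.
Section~\ref{sec:mot} treats concentration and geometric fixed points.
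Theorem~\ref{thm:A} is proven in Section~\ref{sec:rec}, and Theorem~\ref{thm:B}
and Corollary~\ref{cor:C} in Section~\ref{sec:torus}.

\section{Preliminaries on stacks}\label{sec:prelim}

\subsection{Conventions}

A \emph{$G$-scheme} is a scheme of finite type over $k$ with a $G$-action which
admits an equivariant immersion into the projective space of a representation. An
\emph{affine bundle} is an equivariant torsor under an equivariant vector bundle.
Every $G$-scheme carries an affine bundle with affine total space
\cite[\S2]{Hoyois}. We say that $Y$ is \emph{bounded by} a standard representation
$V$ if some affine bundle $\tilde Y\to Y$ admits a closed equivariant embedding
into some $V^{\oplus n}$. This holds for all large $V$, and is preserved by fibre
products.

In case (R) we use the following standard facts \cite{Luna,Luna2}. The normalizer
of a reductive subgroup $H$ is reductive, and $G/H$ is affine. In an affine
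$G$-variety, the stabilizers of points with closed orbit are reductive and fall
into finitely many conjugacy classes. An $H$-fixed point has closed $G$-orbit if
and only if it has closed $N_G(H)$-orbit (Luna's criterion).

\subsection{Fixed loci}\label{ssec:fixed}

Let $H\subseteq G$ be reductive. Since $H$ is linearly reductive, the functor
$Y\mapsto Y^H$ preserves smooth morphisms, vector bundles and affine bundles. It
also preserves fibre products, open immersions and Nisnevich squares. It takes
values in $N_G(H)/H$-schemes, by Sumihiro's theorem applied to the fixed locus of
the ambient projective space.

\begin{defn}
Let $E$ be an equivariant vector bundle on $Y$. An invariant closed subscheme
$Z\subseteq Y$ is \emph{cut out by $E$} if there is an affine bundle
$\tilde Y\to Y$ and an invariant section of some $E^{\oplus n}$ over $\tilde Y$
whose zero scheme is an affine bundle over $Z$.
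\end{defn}

\begin{lem}\label{lem:cut}
Suppose that $Y$ is bounded by $V$, and let $K\subseteq K'$ be reductive
subgroups. Then $Y^{K'}\subseteq Y^K$ is cut out by $V^K/V^{K'}$, equivariantly
for $N_G(K)\cap N_G(K')$. If $V^K=V^{K'}$, then $Y^K=Y^{K'}$.
\end{lem}
\begin{proof}
The map $\tilde Y^K\to(V^K/V^{K'})^{\oplus n}$ has zero scheme $\tilde Y^{K'}$.
If $V^K=V^{K'}$, then the faithfully flat map $\tilde Y^K\to Y^K$ factors through
$Y^{K'}$.
\end{proof}

\subsection{Saturated subgroups}

Fix a standard $V$. For a reductive subgroup $H$, let $\bar H$ be the pointwise
stabilizer of $V^H$. Thus $V^{\bar H}=V^H$.

\begin{lem}
The group $\bar H$ is reductive, hence $V$-saturated. The poset $P_V$ is finite.
Every reductive subgroup is $V$-saturated for all large $V$.
\end{lem}
\begin{proof}
In case (T), $\bar H$ is an intersection of kernels of weights of $V$, and the
first two claims are clear. In case (R), $V$ has a nondegenerate invariant
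quadratic form, which remains nondegenerate on $V^H$. Pad an orthonormal basis of
$V^H$ with zeros to get a point $v\in V^{\oplus\dim V}$ with stabilizer $\bar H$.
Its $N_G(H)$-orbit is closed, because $N_G(H)$ acts through a closed subgroup of
$\mathrm{O}(V^H)$. By Luna's criterion $Gv$ is closed, and both claims follow.
The last claim holds because $G/H$ is affine, so that $H$ is the stabilizer of a
vector in some representation.
\end{proof}

\subsection{Flags}\label{ssec:flags}

For reductive subgroups $K$ and $H$ we have:
\begin{equation}\label{eq:open}
 \text{the orbits of the centralizer $C_G(K)$ on $(G/H)^K$ are open.}
\end{equation}
Indeed, $\mathfrak g^K$ surjects onto each tangent space. Hence the conjugates of
$K$ contained in $H$ form finitely many $H$-conjugacy classes. For a flag
$\sigma=(H_0\subsetneq\dots\subsetneq H_s)$, set $N_\sigma=\bigcap_i N_G(H_i)$.
This is the normalizer of $H_0$ in $N_{(H_1,\dots,H_s)}$, and the latter group
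contains $H_1$. By induction on $s$, the group $N_\sigma$ is reductive and each
type $\tau\in J_V$ comprises finitely many conjugacy classes of flags.

The stack $\sX_\tau$ has a description free of choices. It classifies a flag of
type $\tau$ and a point of $X$ fixed by its largest member, modulo $G$, rigidified
along the smallest member in the sense of \cite[App.~A]{AOV}. It therefore has two
compatible functorialities.
\begin{itemize}
\item[(a)] For $\tau\subseteq\tau'$, passing to subflags gives
$\sX_{\tau'}\to\sX_\tau$. The inverse image of $E_\tau$ is a direct summand of
$E_{\tau'}$.
\item[(b)] Let $V\subseteq V'$, with $X$ bounded by $V$. Saturating the members of
a flag with respect to $V$ and deleting repetitions gives a map $J_{V'}\to J_V$,
$\tau\mapsto\bar\tau$. Since $X^{H_s}=X^{\bar H_s}$ by Lemma~\ref{lem:cut}, we get
$\sX_\tau\to\sX_{\bar\tau}$. The inverse image of $E_{\bar\tau}$ is a direct
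summand of $E_\tau$.
\end{itemize}

\subsection{Test schemes}

\begin{defn}
Let $H\subseteq G$ be reductive, with $N=N_G(H)$ and $W=N/H$. A \emph{test scheme
of type $H$} is a $G$-scheme $Z=G\times^N U$, where $U$ is a $W$-torsor over a
smooth affine scheme. We write $H_z$ for the stabilizer of $z\in Z$. We write
$V_Z$ for the vector bundle on $[Z/G]=[U/N]$ with fibres $V/V^{H_z}$.
\end{defn}

Let $\sF(Y)$ be the set of reductive subgroups $H$ with $Y^H\ne\varnothing$. It is
unchanged on passing to an affine bundle.

\begin{lem}\label{lem:test}
Let $Y$ be a smooth affine $G$-scheme.
\begin{itemize}
\item[(i)] Under conjugation and passage to reductive subgroups, $\sF(Y)$ is
generated by finitely many members.
\item[(ii)] If $H\in\sF(Y)$ is maximal, then $G\times^N Y^H$ is a test scheme of
type $H$, and its map to $Y$ is a closed immersion.
\end{itemize}
\end{lem}
\begin{proof}
In case (T) there are finitely many stabilizers. If $H$ is maximal, then $T/H$
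acts freely on the smooth affine scheme $Y^H$, which is therefore a torsor over
its affine quotient.

In case (R), a nonempty $Y^H$ contains a closed $N$-orbit, and so a point with
closed $G$-orbit. This gives (i). For (ii), the slice theorem \cite{Luna} says
that $Y$ has the form $G\times^K S$ \'etale-locally on $Y/\!\!/G$, with
$K\in\sF(Y)$. Such a chart has $H$-fixed points only if $K$ is conjugate to $H$.
For $K=H$ its fixed locus is $W\times S^H$, and the map in question is
$G\times^H S^H\to G\times^H S$. So the map is a closed immersion, and $W$ acts
freely on $Y^H$. By the slice theorem again, $Y^H$ is a torsor over its affine
quotient.
\end{proof}

\section{Motivic homotopy theory on stacks}\label{sec:mot}

\subsection{Genuine and Borel-type categories}\label{ssec:SH}

Let $\Sm^G_X$ be the category of smooth $G$-schemes over $X$. We use the following
results of \cite{Hoyois}. For the dependence on the stack alone, see also
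\cite[App.~A]{KR}.
\begin{itemize}
\item There is a symmetric monoidal functor $\Sm^G_X\to\SH([X/G])$, written
$Y\mapsto[Y]$. It is universal among such functors to stable presentably symmetric
monoidal $\infty$-categories which satisfy Nisnevich excision, invert affine
bundles, and make the Thom objects $[E]/[E\smallsetminus0]$ of vector bundles on
$X$ invertible. We write $F\vb{E}$ for the Thom twists.
\item The category $\D([X/G])$ is compactly generated by the objects $[Y]\vb{-V}$,
for representations $V$. It depends only on the stack $[X/G]$, and is the usual
category when this stack is a quasi-projective scheme. We write $\Dc$ for the
compact objects.
\item For smooth $p$, the functor $p^*$ has a left adjoint $p_\sharp$ satisfying
base change and the projection formula. If $p$ is an affine bundle, then $p^*$ is
fully faithful.
\item For a closed immersion $i$ with open complement $j$, the functor $i_*$ is
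fully faithful, and $j_\sharp j^*\to\mathrm{id}\to i_*i^*$ is an exact triangle.
\item For a closed pair $Z\subseteq Y$ in $\Sm^G_X$ with normal bundle $\nu$,
deformation to the normal bundle gives
$[Y]/[Y\smallsetminus Z]\simeq[\nu]/[\nu\smallsetminus0]$, compatibly with the
maps from $[Z]$.
\end{itemize}

We define $\DB(\sX)$ as the limit of the categories $\D(S)$ over all affine
schemes $S$ of finite type mapping to $\sX$. This is the lisse extension of
\cite{KR}. The functors $f^*$ and $p_\sharp$, homotopy invariance and the
localization triangle are inherited termwise. There is a functor
$\D(\sX)\to\DB(\sX)$, which is an equivalence for schemes. We let $\DBc(\sX)$ be
the thick subcategory generated by the image of $\Dc(\sX)$.

\subsection{Concentration}

The \emph{Euler class} of a vector bundle $E$ is the map
$e(E):\mathbf 1\to\mathbf 1\vb{E}$ induced by the zero section. Its fibre is
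$[E\smallsetminus0]$. It is multiplicative in direct sums, and it is null if $E$
has a nowhere vanishing section.

Let $\C$ be a compactly generated tensor category containing such a class $e$. We
write $\C[e^{-1}]$ for its localization along $F\mapsto\varinjlim_n F\vb{nE}$. For
small $\C$, the same symbol denotes the compact objects of $(\Ind\C)[e^{-1}]$. The
mapping spectra between objects of $\C$ then become
\begin{equation}\label{eq:tel}
 \varinjlim_n\Map(F,F'\vb{nE}).
\end{equation}

\begin{prop}\label{prop:conc}
Let $E$ be a vector bundle on $[X/G]$, and set $e=e(E)$.
\begin{itemize}
\item[(i)] If $Z\subseteq X$ is cut out by $E$, then restriction to $Z$ is an
equivalence on $\D(-)[e^{-1}]$ and is fully faithful on $\DBc(-)[e^{-1}]$.
\item[(ii)] If a closed pair $Z\subseteq Y$ in $\Sm^G_X$ is cut out by $E$, then
$[Z]\to[Y]$ becomes invertible on inverting $e$.
\end{itemize}
\end{prop}
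\begin{proof}
(i) On an affine bundle over $X\smallsetminus Z$, some $E^{\oplus n}$ has a
nowhere vanishing section. Hence $e^n$ is null on $X\smallsetminus Z$, and it acts
by zero on every $j_\sharp j^*F'$. Both claims follow from the localization
triangle and \eqref{eq:tel}.

(ii) By homotopy invariance, we may assume that $Z$ is the zero scheme of a
section of $E^{\oplus n}$. Its derivative embeds the normal bundle $\nu$ in
$E^{\oplus n}|_Z$. So $E^{\oplus n}$ has nowhere vanishing sections on both
$Y\smallsetminus Z$ and $\nu\smallsetminus0$, and their motives vanish after
inverting $e$. By purity, $[Z]\to[Y]$ is then identified with the isomorphism
$[Z]\to[\nu]$.
\end{proof}

\subsection{Geometric fixed points}

Let $H\subseteq G$ be reductive, with $N=N_G(H)$ and $W=N/H$, and let $X$ be an
$N$-scheme. By \S\ref{ssec:fixed} and the universal property, $Y\mapsto Y^H$
extends to a symmetric monoidal functor
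\[ \Phi^H:\D([X/N])\to\D([X^H/W]). \]
It commutes with inverse images. We write $[e_H^{-1}]$ for the inversion of the
classes $e(V/V^H)$, for all standard representations $V$ of $G$. Over a test
scheme $Z$ of type $H$, these are the classes $e(V_Z)$.

\begin{prop}\label{prop:geom}
The functor $\Phi^H$ induces an equivalence
$\D([X/N])[e_H^{-1}]\simeq\D([X^H/W])$.
\end{prop}
\begin{proof}
It inverts these classes because $(V/V^H)^H=0$. An affine $N$-scheme $Y$ is closed
in the affine $G$-scheme $G\times^NY$, so it embeds in some $V^{\oplus n}$. As in
Lemma~\ref{lem:cut}, it follows that for every $N$-scheme $Y$, the subscheme $Y^H$
is cut out by some $V/V^H$. By Proposition~\ref{prop:conc}(i) we may assume that
$X=X^H$.

Let $L$ be the localization functor and $q:[X/N]\to[X/W]$ the projection. Clearly
$\Phi^Hq^*\simeq\mathrm{id}$. The inclusions $Y^H\subseteq Y$ define a symmetric
monoidal transformation $Lq^*\Phi^H\to L$ on $\Sm^N_X$. It is invertible by
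Proposition~\ref{prop:conc}(ii). The universal property extends it to an
isomorphism on $\D([X/N])$. Thus $Lq^*$ is the required inverse.
\end{proof}

\subsection{Conservativity}

\begin{prop}\label{prop:cons}
Let $C\in\D(BG)$. Suppose that for every $H$, every test scheme $Z$ of type $H$
and every integer $m$, we have
\[ \Map_{[Z/G]}\big(\mathbf 1,\,C|_Z[e_H^{-1}]\vb{m}\big)=0. \]
Then $C=0$.
\end{prop}
\begin{proof}
A smooth affine scheme over $U/W$ gives another test scheme. So by
Proposition~\ref{prop:geom}, the hypothesis says that $C|_Z[e_H^{-1}]=0$ for all
test schemes $Z$.

We show that $C|_Y=0$ for every smooth $G$-scheme $Y$, by induction on $\sF(Y)$.
Subgroups of $G$ satisfy the descending chain condition. By K\"onig's lemma, so do
finitely generated families of subgroups, so the induction is legitimate by
Lemma~\ref{lem:test}(i).

We may assume that $Y$ is affine and nonempty. Choose a maximal $H\in\sF(Y)$, and
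let $Z\subseteq Y$ be the test scheme of Lemma~\ref{lem:test}(ii). The schemes
$Y\smallsetminus Z$ and $V_Z\smallsetminus0$ map to $Y$ and have no $H$-fixed
points, so $C$ vanishes on them by induction. The second vanishing gives
$[V_Z\smallsetminus0]\otimes C|_Z=0$, so every $e(V_Z)$ is invertible on $C|_Z$.
Hence $C|_Z=C|_Z[e_H^{-1}]=0$. The localization triangle now gives $C|_Y=0$.
\end{proof}

\section{Reconstruction}\label{sec:rec}

\subsection{The comparison functor}

For $V$ bounding $X$, we set
\[
 \R_V(X)=\varprojlim_{\tau\in J_V}\DBc(\sX_\tau)[e(E_\tau)^{-1}],\qquad
 \R(X)=\varinjlim_V\R_V(X),
\]
using inverse images along the maps (a) and (b) of \S\ref{ssec:flags}. These are
idempotent complete stable symmetric monoidal $\infty$-categories, contravariant
in $X$. For a reductive subgroup $H$, evaluation at the one-element chain $\{H\}$
is defined for large $V$. It gives a functor
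$\ev_H:\R(X)\to\DBc([X^H/W])$.

\begin{constr}\label{constr:Psi}
Let $Y\in\Sm^G_X$ be bounded by $V$. Each $\sY_\tau\to\sX_\tau$ is smooth, and
$Y\mapsto\sY_\tau$ preserves products. For $\tau\subseteq\tau'$ we have a closed
immersion of smooth $\sX_{\tau'}$-stacks
\begin{equation}\label{eq:imm}
 \sY_{\tau'}\hookrightarrow\sY_\tau\times_{\sX_\tau}\sX_{\tau'}.
\end{equation}
If $K\subseteq K'$ are the largest members of the two flags, then this is the
inclusion $Y^{K'}\subseteq Y^K\times_{X^K}X^{K'}$. By Lemma~\ref{lem:cut} it is
cut out by $V^K/V^{K'}$, which is a summand of $E_{\tau'}$.

The maps \eqref{eq:imm} are transitive, natural in $Y$, and compatible with
products. They thus make the functors $Y\mapsto[\sY_\tau]$ into an oplax cone of
symmetric monoidal functors. By Proposition~\ref{prop:conc}(ii), its structure
maps are invertible in the localized categories. So it is a cone, and it defines a
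symmetric monoidal functor to $\R_V(X)$.

For the maps (b), the analogue of \eqref{eq:imm} is an isomorphism, by
Lemma~\ref{lem:cut}. We can therefore pass to the colimit over $V$ and obtain a
symmetric monoidal functor $\Sm^G_X\to\R(X)$. Excision, homotopy invariance and
the invertibility of Thom objects can be checked at each $\tau$, where they follow
from \S\ref{ssec:fixed}. The universal property and extension of scalars to
$\Lambda$ yield a symmetric monoidal functor
\[ \Psi:\D([X/G])\to\Ind\R(X). \]
It preserves colimits and compact objects, and commutes with inverse images.
\end{constr}

By construction, $\ev_H\Psi$ is the Borel-type image of $\Phi^H$. At a flag with
largest member $K$, the class $\Psi(e(E))$ is $e(E^K)$.

\subsection{Base change}

\begin{lem}\label{lem:sharp}
Let $p:X'\to X$ be a smooth morphism of $G$-schemes. Then $p^*:\R(X)\to\R(X')$ has
a left adjoint $p_\sharp$. It satisfies the projection formula, and
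$p_\sharp\Psi\simeq\Psi p_\sharp$.
\end{lem}
\begin{proof}
Let $V$ bound $X$ and $X'$. For each $\tau$, the functor $p_{\tau\sharp}$
preserves constructible objects and satisfies the projection formula. It thus
induces a left adjoint on the localized categories. We check that these adjoints
commute with the transition functors.

For the maps (b), the relevant squares of stacks are cartesian, and this is smooth
base change. For the maps (a), factor $p_{\tau'}$ as
\[
 \sX'_{\tau'}\xrightarrow{\ i\ }\sX'_\tau\times_{\sX_\tau}\sX_{\tau'}
 \xrightarrow{\ q\ }\sX_{\tau'}.
\]
By smooth base change, we need $(qi)_\sharp i^*\to q_\sharp$ to be invertible
after localization. By adjunction, this follows if $i^*$ is fully faithful after
localization. That is Proposition~\ref{prop:conc}(i), applied to \eqref{eq:imm}.

Hence $p_\sharp$ exists and is computed termwise, and the projection formula
follows. The exchange map $p_\sharp\Psi\to\Psi p_\sharp$ is termwise the identity
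on the objects $[Y]$. By the projection formula it is invertible on all
generators.
\end{proof}

\subsection{Reconstruction over a test scheme}

\begin{lem}\label{lem:collapse}
Let $P$ be a finite poset, $J$ its poset of nonempty chains, and $h\in P$. Let $m$
be a functor from $J$ to a stable $\infty$-category such that:
\begin{itemize}
\item[(i)] $m(\tau)=0$ unless $\max\tau\le h$;
\item[(ii)] $m(\tau)\to m(\tau\cup\{h\})$ is invertible if $\max\tau<h$.
\end{itemize}
Then $\varprojlim m\to m(\{h\})$ is invertible.
\end{lem}
\begin{proof}
Let $J'\subseteq J$ consist of the chains with $\max\tau=h$. A chain $\tau$ is
contained in a member of $J'$ only if $\max\tau\le h$, and then $\tau\cup\{h\}$ is
the smallest such member. So (i) and (ii) say that $m$ is right Kan extended from
$J'$. The poset $J'$ has initial object $\{h\}$.
\end{proof}

\begin{prop}\label{prop:key}
Let $Z=G\times^NU$ be a test scheme of type $H$, and set $X'=X\times Z$. Then
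$\Psi$ induces an equivalence
\[ \Dc([X'/G])[e_H^{-1}]\simeq\R(X')[e_H^{-1}]. \]
\end{prop}
\begin{proof}
The stack $\sX'_{\{H\}}$ is the scheme $S=(X^H\times U)/W$. Consider the functors
\[
 \Dc([X'/G])[e_H^{-1}]\xrightarrow{\ \Psi\ }\R(X')[e_H^{-1}]
 \xrightarrow{\ \ev_H\ }\Dc(S).
\]
The composite is an equivalence, by Proposition~\ref{prop:geom} for the $N$-scheme
$X\times U$. So it is enough to show that $\ev_H$ is fully faithful.

Take $V$ so large that it bounds $X$ and $Z$, and that $H$ is $V$-saturated. The
bundle $V_Z$ is a summand of $Z\times V$, and $V_Z\smallsetminus0$ carries the
affine bundle $\{(v,\xi):\xi(v)=1\}\subseteq V_Z\oplus V_Z^\vee$. So both are
bounded by $V$, and $\Psi(e(V_Z))$ is defined in $\R_V(X')$. The category
$\R(X')[e_H^{-1}]$ is the filtered colimit of the categories
$\R_V(X')[e(V_Z)^{-1}]$. It thus suffices to treat one such $V$.

Let $F,F'\in\R_V(X')$. The colimit \eqref{eq:tel} commutes with the finite limit
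over $J_V$. So the localized mapping spectrum from $F$ to $F'$ is
$\varprojlim_\tau m(\tau)$, where $m(\tau)$ is the mapping spectrum from $F_\tau$
to $F'_\tau$ in
\[ \DBc(\sX'_\tau)\big[e(E_\tau)^{-1},\,e(V_Z^{H_s})^{-1}\big]. \]
The fibre of $V_Z^{H_s}$ at $z\in Z^{H_s}$ is $V^{H_s}/V^{H_z}$. Altogether we are
therefore inverting the Euler class of the bundle with fibres $V^{H_0}/V^{H_z}$.

We apply Lemma~\ref{lem:collapse}, with $h$ the class of $H$. Condition (i) holds
because $Z^{H_s}$ is empty unless $H_s$ is subconjugate to $H$.

For (ii), fix a flag $\sigma$ of type $\tau$ whose largest member $K$ is properly
subconjugate to $H$. Set $\tau^+=\tau\cup\{h\}$. The map $z\mapsto H_z$ fibres
$Z^K$ over the variety $\Omega=(G/H)^K/W$ of conjugates $H'$ of $H$ containing $K$.
Its fibres are the schemes $Z^{H'}$. The classes of flags of type $\tau^+$
extending $\sigma$ are the $N_\sigma$-orbits on $\Omega$. Since $N_\sigma$ contains
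$C_G(K)$, these orbits are open and closed by \eqref{eq:open}. So over the
component of $\sigma$, the map $\sX'_{\tau^+}\to\sX'_\tau$ is the quotient by
$W_\sigma$ of the closed immersion
\[ \{(x,z): x\in X^{H_z}\}\hookrightarrow X^K\times Z^K. \]
Choose an affine bundle $\tilde X\subseteq V^{\oplus n}$ over $X$. On
$\tilde X^K\times Z^K$, consider the section of $(V_Z^K)^{\oplus n}$ which sends
$(\tilde x,z)$ to the class of $\tilde x$ modulo $(V^{H_z})^{\oplus n}$. Its zero
scheme is $\{(\tilde x,z):\tilde x\in\tilde X^{H_z}\}$. So the immersion is cut
out by $V_Z^K$, whose Euler class we have inverted. The classes inverted at $\tau$
and at $\tau^+$ agree, both being that of $V^{H_0}/V^{H_z}$. By
Proposition~\ref{prop:conc}(i), the map $m(\tau)\to m(\tau^+)$ is invertible.

Hence $\varprojlim m\simeq m(\{h\})=\Map(\ev_HF,\ev_HF')$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

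Let $\C(X)$ stand for either $\D([X/G])$ or $\Ind\R(X)$. Both are modules over
$\D(BG)$, the second through $\Psi$. For $F,F'\in\C(X)$ with $F$ compact, define
$\sH(F,F')\in\D(BG)$ by
\[ \Map(\theta,\sH(F,F'))=\Map(\theta\otimes F,F'). \]
Let $Z$ be a test scheme of type $H$, and let $p:X\times Z\to X$ be the
projection. Take for $\theta$ the $\sharp$-direct images of the objects
$\mathbf 1\vb{-nV_Z}$ on $[Z/G]$, and pass to the colimit over $n$ and $V$. By
Lemma~\ref{lem:sharp} we find
\begin{equation}\label{eq:hom}
 \Map_{[Z/G]}\big(\mathbf 1,\sH(F,F')|_Z[e_H^{-1}]\big)
 \simeq\Map_{\C(X\times Z)[e_H^{-1}]}(p^*F,p^*F').
\end{equation}
The same holds with a twist $\vb{m}$, which can be absorbed into $F'$.

Let $F,F'\in\Dc([X/G])$. By \eqref{eq:hom} and Proposition~\ref{prop:key}, the
cofibre of $\sH(F,F')\to\sH(\Psi F,\Psi F')$ satisfies the hypothesis of
Proposition~\ref{prop:cons}. It therefore vanishes. Taking global sections shows
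that $\Psi$ is fully faithful on compact objects, and hence on all objects.

It remains to show that an object $F'\in\Ind\R(X)$ vanishes if it is right
orthogonal to the image of $\Psi$. By Lemma~\ref{lem:sharp}, $p^*F'$ is right
orthogonal to the image of $\Psi$ over $X\times Z$. So is $p^*F'[e_H^{-1}]$, which
is a filtered colimit of twists of $p^*F'$. By Proposition~\ref{prop:key} we get
$p^*F'[e_H^{-1}]=0$. Now \eqref{eq:hom} and Proposition~\ref{prop:cons} give
$\sH(F,F')=0$ for every $F\in\R(X)$. Thus $F'=0$.

So $\Psi$ is an equivalence, and the theorem follows on passing to compact
objects. \qed

\section{Torus reconstruction}\label{sec:torus}

In this section $G=T$ is a split torus over a field $k$.

\subsection{Generators}

\begin{lem}\label{lem:cell}
For any $\Lambda$, the category $\D(BT)$ is generated by the twists of objects of
$\Dc(k)$ by virtual representations.
\end{lem}
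\begin{proof}
Let $C$ be right orthogonal to these twists. We check that $C|_Z[e_H^{-1}]=0$ for
each test scheme $Z=U$. This is a Zariski-local question on $U/W$, and
$W$-torsors are Zariski-locally trivial. So it is enough to verify the hypothesis
of Proposition~\ref{prop:cons} for $Z=W\times S$, where $T$ acts trivially on $S$.
The motive $[W]$ is the tensor product of the fibres of the classes $e(\chi)$, for
$\chi$ in a basis of $X^*(W)$. The bundles $V_Z$ come from representations of $T$.
Hence $\Map([Z]\vb{-nV_Z},C\vb{m})=0$ for all $n$ and $m$, and so $C=0$.
\end{proof}

\subsection{Formality}

From now on $\Lambda$ is rational motivic cohomology, so that $\D(k)=\DM(k)_\Q$.
Its compact objects are dualizable \cite{CD}. The object $\Q\vb{-1}$ is invertible
and its exterior square vanishes. It therefore determines a symmetric monoidal
functor $\iota:\Gr\to\D(k)$, which sends a line in degree one to $\Q\vb{-1}$.

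\begin{prop}\label{prop:formal}
There are symmetric monoidal equivalences
\[ \Ind\DBc(B(T/H))\simeq\mathrm{Mod}_{\iota(S_H)}(\D(k)), \]
natural in the subgroup $H$. Under the Thom isomorphism, $e(\chi)$ corresponds to
multiplication by $\chi\in S_H$.
\end{prop}
\begin{proof}
Let $f:B(T/H)\to\Spec k$ be the projection, and let $O_H=f_*\mathbf 1$ be the
Borel-type direct image. In $\DB$, twists by representations are Tate twists. So
by Lemma~\ref{lem:cell}, the category $\DBc(B(T/H))$ is generated by $f^*\Dc(k)$.
Since the objects of $\Dc(k)$ are dualizable, we have
\[ \Map(f^*F,f^*F')=\Map(F,O_H\otimes F') \]
for $F,F'\in\Dc(k)$. This identifies $\Ind\DBc(B(T/H))$ with the category of
$O_H$-modules, naturally in $H$. It remains to identify the diagram of commutative
algebras $H\mapsto O_H$.

The motive of $B\Gm$ is that of $\mathbf P^\infty$ \cite{KR}. The projective
bundle formula thus gives
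\[ O_H\simeq\prod_{i\ge0}\Sym^i(X^*(T/H)_\Q)\otimes\Q\vb{-i}, \]
where the $i$th factor is spanned by the $i$-fold products of first Chern classes.
Motivic cohomology of smooth schemes vanishes in negative weights. So a compact
object maps nontrivially to only finitely many factors, and the product is a
direct sum.

Let $I_H$ be the fibre of the augmentation $O_H\to\Q$ given by the base point. Let
$L_H$ be its coreflection into $\DM^{\mathrm{eff}}(k)_\Q\vb{-1}$. Both are
functorial in $H$. The same vanishing shows that
$L_H\simeq X^*(T/H)_\Q\otimes\Q\vb{-1}$. The finite sums of copies of $\Q\vb{-1}$
span an ordinary category, equivalent to that of finite-dimensional vector spaces.
So this isomorphism, which is given by $c_1$, is an isomorphism of diagrams. The
maps $L_H\to O_H$ now induce a map of diagrams of commutative algebras
$\iota(S_H)=\Sym(L_H)\to O_H$. It is invertible by the displayed formula. The
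last claim is the identity $e(\chi)=c_1(\chi)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

We localize the equivalences of Proposition~\ref{prop:formal}, and then take the
limit over $J_V$ and the colimit over $V$. This gives a symmetric monoidal functor
\[ \Ind\A(T)\otimes_\Gr\D(k)\to\Ind\R(\pt)\simeq\D(BT). \]
Let $a,a'\in\varprojlim_{J_V}\Perf(S_\tau)$ and $F,F'\in\Dc(k)$. At level $V$, the
mapping spectra from $a\otimes F$ to $a'\otimes F'$ in the source and in the
target are
\[
 \Map\big(F,\ \iota(\textstyle\varprojlim_\tau h_\tau)\otimes F'\big)
 \quad\text{and}\quad
 \textstyle\varprojlim_\tau\Map\big(F,\ \iota(h_\tau)\otimes F'\big),
\]
where $h_\tau\in\Gr$ is the graded mapping complex from $a_\tau$ to $a'_\tau$.
These agree because $J_V$ is finite. Passing to the colimit over $V$, we see that
the functor is fully faithful.

By Lemma~\ref{lem:cell}, it remains to lift $\Psi(\mathbf 1\vb{\chi})$ to an
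invertible object of $\A(T)$, for each character $\chi\neq0$. This object is
already defined at level $V=\chi\oplus\chi^\vee$. There the saturated subgroups are
$T$ and $\ker\chi$, and the diagram of rings is
\[ \Q\to\Q[\chi^{\pm1}]\leftarrow\Q[\chi]. \]
By Construction~\ref{constr:Psi}, the object consists of the unit on the left and
the twisted unit on the right, glued by multiplication by $\chi$. These data define
an invertible object of $\A(T)$. \qed

\subsection{Example: elliptic cohomology}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Let $\tau=(H_0\subsetneq\dots\subsetneq H_s)\in J_V$. Regard the completed local
ring of $A_{T/H_0}$ at the origin as a quasi-coherent algebra on $A_{T/H_0}$. Pull
it back to $A_T$, and localize it away from the divisors $\{\chi=0\}$, where
$\chi$ runs through the weights of $V$ which are nontrivial on $H_s$. Call the
result $\sO_\tau$.

The invariant differential determines a formal logarithm $\log_A$. The assignment
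$\chi\mapsto\log_A\circ\chi$ defines ring maps $S_\tau\to\sO_\tau$, compatible
with the transitions (a) and (b) of \S\ref{ssec:flags}. Forgetting gradings, we
get lax symmetric monoidal functors
\[
 \varprojlim_{J_V}\Perf(S_\tau)\to\QCoh(A_T),\qquad
 a\mapsto\varprojlim_\tau\,a_\tau\otimes_{S_\tau}\sO_\tau,
\]
with comparison maps for $V\subseteq V'$.

We compute the derived fibre at a point $x\in A_T$. Let $H$ be the intersection of
the kernels of the weights $\chi$ of $V$ with $\chi(x)=0$. If
$H_s\not\subseteq H$, then we have removed a divisor through $x$, so the fibre of
$\sO_\tau$ vanishes. If $H_s\subsetneq H$, then adjoining $H$ to $\tau$ only
removes divisors which miss $x$. So Lemma~\ref{lem:collapse} applies. Since $x$
maps to the origin of $A_{T/H}$, the fibre of our functor at $x$ is
\[ a\mapsto a_{\{H\}}\otimes_{S_H}\kappa(x), \]
where $S_H$ acts through its augmentation.

This functor is symmetric monoidal, and it is unchanged when $V$ is enlarged. On a
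noetherian scheme, derived fibres detect isomorphisms. So our functors are
symmetric monoidal and the comparison maps are invertible. We obtain a symmetric
monoidal functor $\Ind\A(T)\to\QCoh(A_T)$. Tensor it with $\DM(k)_\Q$ over $\Gr$,
apply Theorem~\ref{thm:B}, and precompose with $\SH(BT)\to\D(BT)$.

For large $V$ we have $H=T_x$. The fibre at $x$ is therefore $\ev_{T_x}$ followed
by the functor forgetting equivariance, with scalars extended to $\kappa(x)$. This
sends $[Y]$ to $\kappa(x)\otimes M(Y^{T_x})$. Finally, the right adjoint of a
symmetric monoidal functor preserves commutative algebras.
\end{proof}

\begin{thebibliography}{AKLPR}

\bibitem[AOV]{AOV} D.~Abramovich, M.~Olsson, A.~Vistoli, \emph{Tame stacks in
positive characteristic}. Ann. Inst. Fourier \textbf{58} (2008).

\bibitem[AKLPR]{AKLPR} D.~Aranha, A.\,A.~Khan, A.~Latyntsev, H.~Park, C.~Ravi,
\emph{The stacky concentration theorem}. arXiv preprint (2024).

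\bibitem[AMR]{AMR} D.~Ayala, A.~Mazel-Gee, N.~Rozenblyum, \emph{Stratified
noncommutative geometry}. Mem. Amer. Math. Soc. (2024).

\bibitem[Ba]{Bachmann} T.~Bachmann, \emph{Motivic spectral Mackey functors}.
arXiv:2205.13926.

\bibitem[BK]{BK} E.~Bouaziz, A.\,A.~Khan, \emph{Equivariant elliptic cohomology
via loop spaces}. arXiv:2611.05707.

\bibitem[CD]{CD} D.-C.~Cisinski, F.~D\'eglise, \emph{Triangulated categories of
mixed motives}. Springer (2019).

\bibitem[GH]{GH} D.~Gepner, J.~Heller, \emph{The tom Dieck splitting theorem in
equivariant motivic homotopy theory}. arXiv:1910.11485.

\bibitem[GM]{GM} D.~Gepner, L.~Meier, \emph{On equivariant topological modular
forms}. arXiv:2004.10254.

\bibitem[GKV]{GKV} V.~Ginzburg, M.~Kapranov, E.~Vasserot, \emph{Elliptic algebras
and equivariant elliptic cohomology}. arXiv:q-alg/9505012.

\bibitem[Gre]{Greenlees} J.\,P.\,C.~Greenlees, \emph{Rational $S^1$-equivariant
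elliptic cohomology}. Topology \textbf{44} (2005).

\bibitem[GS]{GS} J.\,P.\,C.~Greenlees, B.~Shipley, \emph{An algebraic model for
rational torus-equivariant spectra}. J. Topol. \textbf{11} (2018).

\bibitem[Groj]{Groj} I.~Grojnowski, \emph{Delocalised equivariant elliptic
cohomology}. In: Elliptic cohomology, Cambridge Univ. Press (2007).

\bibitem[Gros]{Gross} P.~Gross, \emph{Tensor generators on schemes and stacks}.
Algebr. Geom. \textbf{4} (2017).

\bibitem[Ho1]{Hoyois} M.~Hoyois, \emph{The six operations in equivariant motivic
homotopy theory}. Adv. Math. \textbf{305} (2017).

\bibitem[Ho2]{HoyoisK} M.~Hoyois, \emph{Cdh descent in equivariant homotopy
K-theory}. Doc. Math. \textbf{25} (2020).

\bibitem[KR1]{KR} A.\,A.~Khan, C.~Ravi, \emph{Generalized cohomology theories for
algebraic stacks}. arXiv:2106.15001.

\bibitem[KR2]{KRconc} A.\,A.~Khan, C.~Ravi, \emph{Cohomological and categorical
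concentration}. Preprint.

\bibitem[Kr]{Krause} A.~Krause, \emph{The Picard group in equivariant homotopy
theory via stable module categories}. arXiv preprint (2020).

\bibitem[Lu1]{Luna} D.~Luna, \emph{Slices \'etales}. M\'em. Soc. Math. France
\textbf{33} (1973).

\bibitem[Lu2]{Luna2} D.~Luna, \emph{Adh\'erences d'orbite et invariants}. Invent.
Math. \textbf{29} (1975).

\bibitem[ST]{ST} N.~Sibilla, P.~Tomasini, \emph{Equivariant elliptic cohomology
and mapping stacks}. arXiv:2303.10146.

\end{thebibliography}
\end{document}
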